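# Uniqueness of free boundary minimal surfaces with connected boundary and dihedral symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that, for every $g\geq1$, the unit ball in $\mathbb R^3$ contains exactly one embedded free boundary minimal surface with connected boundary, genus $g$ and dihedral symmetry $\mathbb D_{g+1}$, up to congruence. It has antiprismatic symmetry, solves an equivariant Steklov maximisation problem and, for large $g$, is the Kapouleas–Wiygul surface.

## 1. Introduction

Free boundary minimal surfaces in the unit ball $B^3$ can by now be produced by gluing, by min-max and by eigenvalue optimisation. Different methods are often expected to yield the same surface, but the uniqueness theorems needed to confirm this are scarce. Carlotto, Franz and Schulz [2, Theorem 1.1] constructed by min-max, for every $g\geq1$, an embedded example with connected boundary, genus $g$ and dihedral symmetry $\mathbb D_{g+1}$. They asked whether it agrees, for large $g$, with the tripling of the disc by Kapouleas and Wiygul [12], and whether it maximises the first Steklov eigenvalue $\sigma_1$ in a suitable sense. We answer both questions by turning their existence theorem into a classification.

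**Theorem 1.1.** *For each $g\geq1$ there is, up to congruence, exactly one embedded free boundary minimal surface $M_g$ in $B^3$ with connected boundary, genus $g$ and dihedral symmetry $\mathbb D_{g+1}$. It has the following properties.*

(i) *Its full symmetry group is the antiprismatic group $\mathbb A_{g+1}$, of order $4(g+1)$.*

(ii) *Every smooth $\mathbb A_{g+1}$-invariant metric $h$ on $M_g$ satisfies $\sigma_1(h)\operatorname{length}_h(\partial M_g)\leq2\mathscr H^2(M_g)$. Equality holds exactly when $h$ is related to the induced metric by an equivariant conformal diffeomorphism which is a homothety on the boundary.*

(iii) *The area of $M_g$ is strictly increasing in $g$ and converges to $3\pi$.*

To define the groups, we write the points of $\mathbb R^3=\mathbb C\times\mathbb R$ as $(w,y)$ and let $\xi_0:=\{w=0\}$ be the vertical axis. The cyclic group $C_n$ is generated by the rotation of angle $2\pi/n$ around $\xi_0$. We set
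$$R_\lambda(w,y):=(e^{2i\lambda}\bar w,y),\qquad J_n(w,y):=(e^{i\pi/n}\bar w,-y).$$
Thus $R_\lambda$ is the reflection in a vertical plane and $J_n$ is a half-turn around a horizontal line. Then $\mathbb D_n:=\langle C_n,J_n\rangle$ and $\mathbb A_n:=\langle C_n,J_n,R_0\rangle$.

For large $m$, the surfaces of [12] and the three-layer disc stackings of Carlotto, Schulz and Wiygul [4, Theorem 1.1] have connected boundary, genus $m-1$ and symmetry $\mathbb A_m$. Hence both are congruent to $M_{m-1}$. The theorem also identifies $M_g$ as the most symmetric example of its topological type.

**Corollary 1.2.** *An embedded free boundary minimal surface in $B^3$ with connected boundary, genus $g\geq1$ and more than $2g+4$ symmetries is congruent to $M_g$.*

The threshold is sharp for all large even $g$, since the five-layer stackings in [4] have exactly $2g+4$ symmetries. The first half of our proof requires nothing more than a rotation.

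**Theorem 1.3.** *Let $\Sigma\subset B^3$ be an embedded free boundary minimal surface with connected boundary and genus $g\geq1$. Suppose that $\Sigma$ is $C_n$-invariant for some $n\geq2$, that $\xi_0\cap\partial\Sigma=\emptyset$, and that $\Sigma/C_n$ is a disc. (The last condition is automatic if $n=g+1$.) Then $\Sigma$ is symmetric in $n$ planes containing $\xi_0$, and it meets each horizontal circle centred on $\xi_0$ at most $2n$ times. Moreover $\sigma_1(\Sigma)=1$, and the corresponding eigenspace is spanned by the coordinate functions.*

Let us place these results in context. Topology alone determines the equatorial disc, by Nitsche [22], and the critical catenoid, by recent work of Chodosh–Gianocca [5] and Parise–Zhu [23]. Karpukhin, Kusner, McGrath and Stern [14] realised every topological type with area below $2\pi$. By (iii), $M_g$ is therefore not determined by its topology when $g$ is large. In general, even topology and symmetry group together do not determine a free boundary minimal surface [3].

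The existence of an antiprismatic example of genus one follows from [2] and [8, Remark 1.2], and Karpukhin and Schulz [15] proved that every such example has Morse index $5$. For surfaces already known to have suitable reflection symmetries, the spectral assertion of Theorem 1.3 goes back to McGrath [20] and Kusner–McGrath [17], whose nodal arguments we adapt. The models for our statements are the characterisations by genus and symmetry of the Costa–Hoffman–Meeks surfaces [11] and of the Lawson surfaces [13].

The proof has two parts. In Section 3 we find a mirror by a variant of Alexandrov reflection [1], related to the Alexandrov function of [16]. Planes rotating around $\xi_0$ have no starting position, since each of them cuts the surface. We show instead that the direction of the horizontal chords of $\Sigma/C_n$ lifts to a real-valued function, and that its maximum singles out a plane of symmetry. Here we use the height and its harmonic conjugate as coordinates; such stream coordinates also appear in [23].

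The additional symmetry leaves a single conformal parameter. In Section 4 we extend the surface by its exterior cone, following Gromov [10] and Ekholm–White–Wienholtz [7], and cut it along concentric spheres. After rescaling, the pieces run through all values of this parameter and never have more area than the original surface. In Section 5 we use them as test maps for the first eigenvalue, in the tradition of [9, 21], so that any two solutions bound each other's area.

In the uniqueness statement the half-turns of $\mathbb D_{g+1}$ may be replaced by any isometry reversing the axis (Proposition 5.2). We expect that the rotation of order $g+1$ alone suffices, but we do not prove this. Theorem 1.3 reduces that question to surfaces whose full symmetry group is $\langle C_{g+1},R_0\rangle$. Whether $M_1$ is unique without any symmetry assumption is also left open.

## 2. The quotient by a rotation

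Throughout, $B^3$ is closed and $\Sigma\subset B^3$ is a compact, connected, properly embedded free boundary minimal surface with connected boundary and genus $g\geq1$. It is real analytic up to the boundary (see [6]) and divides the ball into two *sides*.

The position vector $X$ is harmonic on $\Sigma$ and satisfies $\partial_\eta X=X$ on $\partial\Sigma$, where $\eta$ is the outer conormal. Consequently the coordinate functions have zero mean on $\partial\Sigma$, $\sigma_1(\Sigma)\leq1$, and $\mathscr H^1(\partial\Sigma)=2\mathscr H^2(\Sigma)$. As $\Sigma$ is not flat, $\partial\Sigma$ lies in no plane, so the symmetry group of $\Sigma$ acts faithfully on $\partial\Sigma$.

We shall use the *two-piece property* of Lima and Menezes [19]: for every plane $\Pi$ through the origin, $\Sigma\setminus\Pi$ has exactly two connected components. We shall also use Courant's theorem [18], by which every eigenfunction for $\sigma_1$ has exactly two nodal domains.

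**Lemma 2.1** (cf. [2, Lemma B.1]). *Let $\Sigma$ be $C_n$-invariant, with $n\geq2$ and $\xi_0\cap\partial\Sigma=\emptyset$. Then the poles lie on different sides of $\Sigma$, and $\xi_0$ meets $\Sigma$ orthogonally in an odd number $2j+1$ of points. The quotient $D:=\Sigma/C_n$ is a Riemann surface with connected boundary, whose genus $\gamma$ satisfies*
$$g=n\gamma+j(n-1).\tag{1}$$
*In particular $n\leq g+1$, and if $n=g+1$ then $\gamma=0$ and $j=1$.*

*Proof.* The generator of $C_n$ has no fixed point on the circle $\partial\Sigma$, so it preserves its orientation. Hence it preserves the orientation of $\Sigma$, the two sides, and both discs of $\partial B^3\setminus\partial\Sigma$. By Brouwer's theorem each of these discs contains a pole. At a point of $\Sigma\cap\xi_0$ the unit normal is fixed by $C_n$, hence vertical. The number of such points is therefore odd, and (1) is the Riemann–Hurwitz formula. □

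**Corollary 2.2.** *Let $G$ be the symmetry group of $\Sigma$, and let $G_0$ be the subgroup preserving both the orientation of $\mathbb R^3$ and the sides. Then $G_0$ is cyclic of order at most $g+1$ and acts freely on $\partial\Sigma$. Moreover $G/G_0$ embeds in $\mathbb Z_2^2$, so that $|G|\leq4(g+1)$.*

*Proof.* The compact group $G_0$ acts faithfully by orientation-preserving isometries of the circle $\partial\Sigma$. It therefore acts freely and is a closed subgroup of the circle group. By Lemma 2.1 it has no element of finite order larger than $g+1$. Finally, $G_0$ is the kernel of a homomorphism $G\to\mathbb Z_2^2$. □

The functions $y$ and $W:=w^n$ descend to $D$. Since they separate the orbits of $C_n$ and $\Sigma$ is embedded, *the map $(W,y)\colon D\to\mathbb C\times\mathbb R$ is injective*.

**Lemma 2.3.** *In the setting of Lemma 2.1, the map $(W,y)$ is a $C^1$ immersion of $D$. Near each point of the axis, $W$ is a $C^1$ chart.*

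*Proof.* Away from the axis the claim is clear. Near a point of $\Sigma\cap\xi_0$, choose a conformal coordinate $z$ on $\Sigma$ in which $C_n$ acts linearly and $w=cz+O(|z|^2)$ with $c\neq0$. Write $w=\varphi+\bar\psi$, where $\varphi,\psi$ are holomorphic and vanish at $0$.

Conformality means that $\varphi'\psi'=-(\partial_zy)^2$, and $\partial_zy=O(|z|^{n-1})$ because $y$ is invariant. Together with the equivariance of $w$, this gives $\varphi=z\varphi_1(z^n)$ and $\psi=z^{2n-1}\psi_1(z^n)$ with $\varphi_1,\psi_1$ holomorphic. In the chart $Z=z^n$ of $D$ we obtain
$$W=Z\Bigl(\varphi_1(Z)+\bar Z^2|Z|^{-2/n}\,\overline{\psi_1(Z)}\Bigr)^n.$$
Since $n\geq2$, the expression in brackets is Lipschitz. Hence $W$ is of class $C^1$, with $dW=c^n\,dZ$ at $Z=0$. □

For the rest of this section, and in Section 3, we assume that $D$ is a disc.

**Lemma 2.4.** *Let $f$ be a $C_n$-invariant Steklov eigenfunction on $\Sigma$ with positive eigenvalue and exactly two nodal domains. Then $f$ has exactly two zeros on $\partial D$, and both are simple.*

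*Proof.* The function $f$ is harmonic on $D$, and the sets $\{f>0\}$ and $\{f<0\}$ are connected. It has zero mean on $\partial D$ and, by analyticity, finitely many zeros there. Four points of $\partial D$ with alternating signs would be joined by two disjoint crossing paths, which is impossible in a disc. So there are exactly two sign changes, and it remains to exclude multiple zeros.

At a multiple zero $p\in\partial D$, the Steklov condition shows that the leading term of $f$ in a conformal half-plane chart is a real multiple of $\operatorname{Re}z^k$, with $k\geq2$. Hence there are three short segments issuing from $p$ into the interior along which $f$ has alternating signs, say $+,-,+$. Join the outer two within the interior of $\{f>0\}$. This produces a Jordan curve on which $f\geq0$ and which encloses points where $f<0$, contradicting the maximum principle. □

**Lemma 2.5.** *Let $x$ be a harmonic conjugate of $y$ on $D$. After adding a constant to $x$, the function $\zeta:=x+iy$ is a conformal diffeomorphism of $D$ onto a smooth domain*
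$$U=\{x+iy:\ |x|\leq b,\ -u_-(x)\leq y\leq u_+(x)\},$$
*where $u_\pm>0$ on $]-b,b[$ and $u_\pm(-b)=u_\pm(b)=0$.*

*Proof.* By the two-piece property, Lemma 2.4 applies to $y$. Along $\partial D$ we have $dx=\pm\partial_\eta y\,ds=\pm y\,ds$ with a fixed sign. Hence $x$ is strictly monotone on each of the two arcs where $y\neq0$, and $d\zeta\neq0$ on $\partial D$. Thus $\zeta$ maps $\partial D$ diffeomorphically onto the union of two graphs as in the statement, and the argument principle applies. □

From now on we identify $D$ with $U$. Since $\partial_xy=0$, Lemma 2.3 shows that $\partial_xW$ vanishes nowhere.

## 3. Finding a mirror

In this section we prove Theorem 1.3. Consider the compact set of horizontal pairs
$$\mathcal P:=\{(p,q)\in U\times U:\ y(p)=y(q),\ x(p)\leq x(q)\}$$
and the function
$$\Phi(p,q):=\frac{W(q)-W(p)}{x(q)-x(p)}\quad\text{if }p\neq q,\qquad\Phi(p,p):=\partial_xW(p).$$
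It is continuous, because $W$ extends to a $C^1$ function on the plane. It has no zeros, because $(W,y)$ is injective and $\partial_xW\neq0$.

By Lemma 2.5, scaling $y$ down to zero retracts $\mathcal P$ onto a triangle. So $\mathcal P$ is contractible, and there is a continuous *real-valued* function $\Theta$ on $\mathcal P$ with $\Phi=|\Phi|e^{i\Theta}$. Let
$$\mathcal Z:=\{(p,q)\in\mathcal P:\ p\neq q,\ |W(p)|=|W(q)|\}.$$
This set contains the pair $(-b,b)$, so it is not empty.

The reflection $R_\lambda$ acts on the $W$-plane by $W\mapsto e^{2in\lambda}\overline W$. Two distinct points of equal modulus are exchanged by exactly one such map, namely the reflection across the perpendicular bisector of their chord. Hence, for $(p,q)\in\mathcal P$ with $p\neq q$,
$$W(q)=e^{2in\lambda}\,\overline{W(p)}\quad\Longleftrightarrow\quad(p,q)\in\mathcal Z\ \text{ and }\ \Theta(p,q)\equiv n\lambda+\tfrac\pi2\pmod\pi.\tag{2}$$
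By continuity, the implication from right to left also holds on the closure $\overline{\mathcal Z}$.

**Lemma 3.1.** *Suppose that the restriction of $\Theta$ to $\overline{\mathcal Z}$ attains its maximum or its minimum at $(p,q)$. If $n\lambda+\pi/2\equiv\Theta(p,q)$ modulo $\pi$, then $R_\lambda\Sigma=\Sigma$.*

*Proof.* The surface $R_\lambda\Sigma$ depends only on $\lambda$ modulo $\pi/n$. Suppose that it differs from $\Sigma$, and let $\tilde p\in\Sigma$ be a lift of $p$. By (2), the point $R_\lambda\tilde p$ lies in $\Sigma$ and is a lift of $q$.

*Case 1: $p\neq q$.* Let $V$ be a small connected neighbourhood of $\tilde p$ in $\Sigma$. By Lemma A.1, the set $R_\lambda V$ contains points on both sides of $\Sigma$. The same is then true of $R_{\lambda+\varepsilon}V$ for all small $\varepsilon$ of either sign, so this connected set meets $\Sigma$.

By (2), we obtain a pair $(p',q')\in\mathcal Z$ close to $(p,q)$ with $\Theta(p',q')\equiv\Theta(p,q)+n\varepsilon$ modulo $\pi$. Since $\Theta$ is continuous, this congruence is an equality. That contradicts the extremality of $(p,q)$.

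*Case 2: $p=q$.* Changing $\lambda$ by a multiple of $\pi/n$, we may assume that $R_\lambda\tilde p=\tilde p$. We claim that $\Sigma\cap R_\lambda\Sigma$ contains points arbitrarily close to $\tilde p$ which lie on none of the mirrors of the reflections $R_{\lambda+k\pi/n}$, $k\in\mathbb Z$.

Such a point and its image under $R_\lambda$ project to a pair in $\mathcal Z$ close to $(p,p)$. By (2) and continuity, $\Theta$ takes the same extremal value at this pair, and we are back in Case 1. It remains to prove the claim.

Suppose first that $\tilde p\notin\xi_0$. The vector $\partial_xW(p)$ is parallel to $e^{i\Theta(p,p)}$, so it is reversed by the reflection of the $W$-plane. Since $w\mapsto w^n$ is conformal near $\tilde p$, the tangent vector $\partial_xX$ is normal to the mirror of $R_\lambda$. Therefore $\Sigma$ and $R_\lambda\Sigma$ are tangent at $\tilde p$.

Choose the chart in Lemma A.1 so that $R_\lambda$ becomes $s_1\mapsto-s_1$. In the boundary case this is possible because the centre $-\tilde p$ of the inversion lies on the mirror. The difference $d$ of the two graph functions is then odd in $s_1$. Its leading term is thus a nonzero multiple of $\operatorname{Im}(s_2+is_1)^k$ with $k\geq2$, which changes sign in $\{s_1>0\}$.

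If $\tilde p\in\partial\Sigma$, the leading term is also even in $s_2$. Then $k$ is odd and at least $3$, and the sign changes in the quadrant $\{s_1>0,\,s_2>0\}$. In either case $d$ has zeros with $s_1>0$ arbitrarily close to the origin, as required.

Suppose now that $\tilde p\in\xi_0$. Near $\tilde p$, the surface is a graph $y=v(w)$. By Lemma 2.3,
$$v(w)=v(0)+L(w^n)+o(|w|^n)$$
for a real linear function $L$ which vanishes on $\partial_xW(p)$. Hence $L$ is invariant under the reflection of the $W$-plane, and $d(w):=v(w)-v(e^{2i\lambda}\bar w)$ is $o(|w|^n)$.

The leading term of $d$ is harmonic, $C_n$-invariant and odd under $R_\lambda$. It is therefore a nonzero multiple of $\operatorname{Im}(e^{-i\lambda}w)^{kn}$ with $k\geq2$. So $d$ has zeros arbitrarily close to $0$ in the open sector $\lambda<\arg w<\lambda+\pi/n$. This proves the claim. □

Since $\overline{\mathcal Z}$ is compact, $\Sigma$ has a vertical mirror. After a rotation around $\xi_0$ we may assume that $R_0\Sigma=\Sigma$.

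**Lemma 3.2.** *We have $W(-\bar\zeta)=\overline{W(\zeta)}$ and, after possibly replacing $x$ by $-x$, also $\operatorname{Im}W>0$ on $U\cap\{x>0\}$. The map $(|W|,y)$ is injective on $U\cap\{x\geq0\}$. In particular, $y$ is strictly monotone along the arc $\partial U\cap\{x\geq0\}$.*

*Proof.* Any symmetry $R_\lambda$ of $\Sigma$ fixes the poles. Hence it preserves the sides and reverses the orientation of $\Sigma$. It induces an anticonformal involution of $U$ preserving $y$, and this can only be $\zeta\mapsto-\bar\zeta$. Taking $\lambda=0$ gives the first identity. It then follows that $e^{2in\lambda}=1$ for every such symmetry.

By injectivity of $(W,y)$, the function $W$ is real precisely on $\{x=0\}$. So $\operatorname{Im}W$ has a constant sign on the connected set $U\cap\{x>0\}$.

By Lemma 3.1 and (2), every pair at which $\Theta|_{\overline{\mathcal Z}}$ is maximal or minimal satisfies $W(q)=\overline{W(p)}$. It therefore belongs to the connected set of mirror pairs $\{(-\bar\zeta,\zeta):\zeta\in U,\ x\geq0\}$. On this set $\Phi$ is purely imaginary, so $\Theta$ is constant there.

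Thus the maximum and the minimum agree. Every pair in $\mathcal Z$ is then extremal, hence a mirror pair, which is the asserted injectivity. The last claim follows because $|W|$ is a function of $y$ on $\partial U$. □

**Lemma 3.3.** *We have $\sigma_1(\Sigma)=1$, and every corresponding eigenfunction is the restriction of a linear function.*

*Proof.* Let $f$ be an eigenfunction for $\sigma_1\leq1$. Let $R$ be one of the reflections $R_{k\pi/n}$, and let $l\neq0$ be a linear function vanishing on its mirror. The surface is transverse to the mirror: otherwise it would locally be an $R$-invariant graph over it, hence flat. So $f-f\circ R=l\phi$ with $\phi$ smooth, and integration by parts gives
$$(\sigma_1-1)\int_{\partial\Sigma}(l\phi)^2=\int_\Sigma|\nabla(l\phi)|^2-\int_{\partial\Sigma}(l\phi)^2=\int_\Sigma l^2|\nabla\phi|^2.$$
Hence $\phi$ is constant, and it vanishes if $\sigma_1<1$.

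Let $f_0$ be the average of $f$ over the group $\langle C_n,R_0\rangle$, which is generated by these reflections. Then $f-f_0$ is linear, and it vanishes if $\sigma_1<1$. If $\sigma_1=1$, we subtract a multiple of $y$ from $f_0$. In both cases we may thus assume that $f_0$ is orthogonal to $1$ and $y$ in $L^2(\partial\Sigma)$, and it suffices to show that $f_0=0$.

Otherwise, by Courant's theorem and Lemma 2.4, $f_0$ has exactly two zeros on $\partial U$, both simple. As $f_0$ is even in $x$, they are mirror images of each other and lie at a common height $c$. By Lemma 3.2, the product $(y-c)f_0$ does not change sign on $\partial U$. This contradicts the orthogonality relations. □

*Proof of Theorem 1.3.* The mirrors are those of $R_{k\pi/n}$ for $k=0,\dots,n-1$. The bound on the intersections with circles follows from Lemma 3.2, and the spectral assertion is Lemma 3.3. □

## 4. Sweeping out the conformal types

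Let now $n=g+1$. We say that $\Sigma$ is *of type $n$* if it is $C_n$-invariant, $\xi_0\cap\partial\Sigma=\emptyset$, and some symmetry of $\Sigma$ exchanges the poles.

**Lemma 4.1.** *After a rotation around $\xi_0$, a surface of type $n$ is $\mathbb A_n$-invariant. It has a fundamental domain $F\subset\{0\leq\arg w\leq\pi/n\}$ which is a curvilinear quadrilateral with consecutive sides $I_1,I_2,I_3,I_4$. Here $I_3=F\cap\partial\Sigma$, while $I_1$, $I_2$ and $I_4$ are fixed pointwise by $R_0$, $R_{\pi/n}$ and $J_n$ respectively.*

*Proof.* By Lemma 2.1 the results of Section 3 apply. Composing the given symmetry with $R_0$ if necessary, we obtain a symmetry $J(w,y)=(e^{2i\mu}\bar w,-y)$. It is a rotation which exchanges the sides, so it reverses the orientation of $\Sigma$. It therefore acts on $U$ as $\zeta\mapsto\bar\zeta$, and
$$W(\bar\zeta)=e^{2in\mu}\,\overline{W(\zeta)}.$$
On $\{x=0\}$ the function $W$ is real and not identically zero, so $e^{2in\mu}=\pm1$. On $\{y=0,\,x>0\}$ it is not real, so the sign is negative. Hence $J\in C_nJ_n$, and $W$ is purely imaginary on $\{y=0\}$.

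By Lemma 2.1, $W$ has exactly three zeros. They lie on $\{x=0\}$ and are permuted by $J$, so they are $0$ and $\pm it$ for some $t>0$. By Lemma 2.3, $W$ changes sign at each of them along this segment. Rotating $\Sigma$ by $\pi/n$ replaces $W$ with $-W$. After doing so if necessary, and choosing the sign of $x$ again, we have $W>0$ between $0$ and $it$, and $W<0$ above $it$.

The quadrant $U\cap\{x\geq0,\,y\geq0\}$ is a fundamental domain for $\mathbb A_n/C_n$, and $\operatorname{Im}W\geq0$ on it. Lift it to $\Sigma$ by means of the root $w=W^{1/n}$ with $0\leq\arg w\leq\pi/n$. The lift is the required domain $F$, with vertices corresponding to $0$, $it$, $iu_+(0)$ and $b$. □

Let $h$ be an $\mathbb A_n$-invariant metric on $\Sigma$. There is a unique $T(h)>0$ such that $(F,h)$ is conformally equivalent to $[0,1]\times[0,T(h)]$, with $I_1,I_2,I_3,I_4$ corresponding to the bottom, left, top and right sides. For the induced metric we write $T(\Sigma)$.

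**Definition 4.2.** A continuous map $Y\colon[0,1]\times[0,T[\,\to B^3$ is *$n$-admissible of height $T$* if

(i) it has finite energy $E(Y):=\int|\nabla Y|^2$;

(ii) it maps the bottom, left and right sides into the fixed sets of $R_0$, $R_{\pi/n}$ and $J_n$ respectively;

(iii) $|Y|\to1$ uniformly at the top side.

**Lemma 4.3.** *Let $\Sigma$ be of type $n$, let $h$ be an $\mathbb A_n$-invariant metric on it, and let $Y$ be $n$-admissible of height $T(h)$. Then*
$$\sigma_1(h)\operatorname{length}_h(\partial\Sigma)\leq4nE(Y).$$
*If equality holds, the components of the equivariant extension of $Y$ to $\Sigma$ belong to the eigenspace of $\sigma_1(h)$.*

*Proof.* Regard $Y$ as a map on $F$ and extend it equivariantly. By (ii) the traces agree along the common sides of the $4n$ copies of $F$. So the extension lies in $H^1(\Sigma;\mathbb R^3)$, has energy $4nE(Y)$, and has unit length on $\partial\Sigma$.

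Its mean over $(\partial\Sigma,h)$ is fixed by $\mathbb A_n$ and hence vanishes. We apply the variational characterisation of $\sigma_1(h)$ to the three components and add the resulting inequalities. □

The next statement provides admissible maps of every height. The case $m<n$ is needed only for the monotonicity of the area.

**Proposition 4.4.** *Let $\Sigma$ be of type $n$ and let $2\leq m\leq n$. For every $T>0$ there is an $m$-admissible map $Y$ of height $T$ such that*
$$4mE(Y)\leq2\mathscr H^2(\Sigma).\tag{3}$$
*The inequality is strict if $m<n$. If $m=n$, then:*

- *for $T<T(\Sigma)$, the inequality is strict;*
- *for $T=T(\Sigma)$, the map $Y$ is the conformal parametrisation of $F$;*
- *for $T>T(\Sigma)$, the map $Y$ is not harmonic.*

*Proof. Step 1: the extended surface.* Attach the exterior cone to $F$, setting
$$F^\infty:=F\cup\{rp:\ p\in I_3,\ r\geq1\}.$$
The cone prolongs $I_2$ and $I_4$ within the fixed sets of $R_{\pi/n}$ and $J_n$. Let $B_R$ be the open ball of radius $R$ around the origin. We claim that
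$$R^{-2}\mathscr H^2(F^\infty\cap B_R)\leq\mathscr H^2(F),\quad\text{with strict inequality for }R<1.\tag{4}$$
For $R\geq1$ equality holds, because $\mathscr H^1(I_3)=2\mathscr H^2(F)$. For $R<1$ the monotonicity formula shows that the difference of the two sides is $\int_{F\setminus B_R}|X^\perp|^2|X|^{-4}$. This is positive, since $\Sigma$ is not flat.

Let $\kappa:=n/m$, and define $S(re^{i\theta},y):=(re^{i\kappa\theta},y)$ for $0\leq\theta\leq\pi/n$. This bi-Lipschitz map preserves $|X|$. It sends the three fixed sets for $n$ into those for $m$. It multiplies the area element of a surface by
$$\sqrt{\kappa^2-(\kappa^2-1)\nu_\theta^2}\leq\kappa,\tag{5}$$
where $\nu_\theta$ is the azimuthal component of the unit normal. By analyticity and Corollary 2.2, $\nu_\theta\neq0$ on a dense open subset of $F$.

Give $F^\infty$ the conformal structure induced by $S$. The conical part is conformal to a flat half-infinite strip. Hence $F^\infty$ can be identified conformally with the upper half of $A:=\{z\in\mathbb C:|z|\geq1\}$, with $I_1$ corresponding to the unit semicircle. Let $\rho$ be the function $|X|$, transported to this upper half and extended evenly to $A$.

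The function $\rho$ is continuous and proper. It has *no local maximum* on $A$. On the conical part and on $I_3$ this is clear. Elsewhere it follows from the invariance of $|X|$ under $\mathbb A_n$ and from $\Delta_\Sigma|X|^2=4$.

*Step 2: the sublevel sets.* Let $R_*<1$ be the maximum of $\rho$ on the unit circle. For $R>R_*$, let $A_R$ be the component of $\{\rho<R\}$ containing that circle.

As $\rho$ has no local maximum, every component of $\{\rho>R\}$ is unbounded. Hence $\{\rho>R\}$ is connected, and for the same reason its closure is $\{\rho\geq R\}$. It follows that $A\setminus A_R$ is connected, so the interior of $A_R$ is a bounded ring domain.

There are therefore a number $T_R>0$ and a unique conformal equivalence
$$\varphi_R\colon\{1\leq|z|<e^{\pi T_R}\}\to A_R,\qquad\varphi_R(1)=1.$$
By uniqueness, $\varphi_R$ commutes with complex conjugation. The upper half of the round annulus is conformal to $[0,1]\times[0,T_R[$, and on it we set
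$$Y_R:=R^{-1}\,S\circ X\circ\varphi_R.$$
Since $\rho\circ\varphi_R\to R$ at the outer circle, this map is $m$-admissible of height $T_R$. It is conformal, so its energy is twice its area. By (4) and (5),
$$4mE(Y_R)\leq8m\kappa\,\mathscr H^2(F)=2\mathscr H^2(\Sigma),$$
and the inequality is strict if $R<1$ or $\kappa>1$.

*Step 3: every height occurs.* The function $R\mapsto T_R$ is nondecreasing. The domains $A_{R'}$ with $R'<R$ exhaust $A_R$, so it is continuous from the left. Likewise $T_R\to\infty$ as $R\to\infty$.

Now let $R_i\searrow R\geq R_*$ and suppose that $\tau:=\lim T_{R_i}>0$. Extend the maps $\varphi_{R_i}$ across the unit circle by reflection. By Montel's theorem a subsequence converges on $\{e^{-\pi\tau}<|z|<e^{\pi\tau}\}$. The limit $\varphi$ maps the unit circle onto itself, so it is univalent by Hurwitz's theorem.

The set $\varphi(\{1\leq|z|<e^{\pi\tau}\})$ is open in $A$, and $\rho\leq R$ on it. As $\rho$ has no local maximum, in fact $\rho<R$ there. For $R=R_*$ this is impossible, since the set contains the unit circle. For $R>R_*$ it shows that the set lies in $A_R$, so that $\tau\leq T_R$.

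Thus $R\mapsto T_R$ is continuous on $]R_*,\infty[$ and tends to $0$ at $R_*$. It therefore takes every positive value.

*Step 4: the case $m=n$.* Here $T_1=T(\Sigma)$, and $Y_1$ parametrises $F$. Smaller heights require $R<1$, and larger heights require $R>1$. In the latter case, if the conformal map $Y_R$ were harmonic, the cone over $I_3$ would be minimal. Then $I_3$, and by analyticity all of $\partial\Sigma$, would lie on a great circle, which is impossible. □

## 5. Comparing two solutions

Surfaces of type $n$ are assumed to be positioned as in Lemma 4.1.

**Lemma 5.1.** *Let $\Sigma$ and $\Sigma'$ be of type $n$, and let $h$ be an $\mathbb A_n$-invariant metric on $\Sigma'$. Then*
$$\sigma_1(h)\operatorname{length}_h(\partial\Sigma')\leq2\mathscr H^2(\Sigma).$$
*If equality holds, there is an equivariant conformal diffeomorphism $Y\colon(\Sigma',h)\to\Sigma$ whose components are eigenfunctions for $\sigma_1(h)$. It is a homothety on the boundary.*

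*Proof.* Let $Y$ be the map of height $T(h)$ which Proposition 4.4 constructs from $\Sigma$, with $m=n$. The inequality follows from Lemma 4.3 and (3).

If equality holds, then $Y$ is harmonic and (3) is an equality. By Proposition 4.4, $T(h)=T(\Sigma)$ and $Y$ is the conformal equivalence between the two fundamental quadrilaterals. Its equivariant extension is the required diffeomorphism. On $\partial\Sigma'$ its conformal factor equals $|\partial_\eta Y|=\sigma_1(h)|Y|=\sigma_1(h)$, which is constant. □

**Proposition 5.2.** *Any two surfaces of type $n$ are congruent.*

*Proof.* Apply Lemma 5.1 to the induced metric on $\Sigma'$. By Lemma 3.3 its first eigenvalue is $1$, so $\mathscr H^2(\Sigma')\leq\mathscr H^2(\Sigma)$. Exchanging the two surfaces shows that equality holds.

By Lemmata 5.1 and 3.3, there is then a linear map $Y$ of $\mathbb R^3$, commuting with $\mathbb A_n$, such that $Y\Sigma'=\Sigma$. The symmetric matrix $Y^{\mathsf T}Y$ commutes with $J_nR_0\colon(w,y)\mapsto(e^{i\pi/n}w,-y)$. Since $n\geq2$, it follows that
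$$|Y(w,y)|^2=\alpha|w|^2+\beta y^2$$
for some constants $\alpha,\beta$. On $\partial\Sigma'$ both this expression and $|w|^2+y^2$ are equal to $1$, while $y$ takes zero as well as nonzero values. Hence $\alpha=\beta=1$, and $Y$ is an isometry. □

*Proof of Theorem 1.1.* Existence is [2, Theorem 1.1]. Let $\Sigma$ be any surface as in the statement, and set $n=g+1$.

If $n\geq3$, the axis $\xi_0$ cannot meet $\partial\Sigma$, because the tangent line to $\partial\Sigma$ at a pole could not be $C_n$-invariant. If $n=2$, the group $\mathbb D_2\cong\mathbb Z_2^2$ acts faithfully by isometries on the circle $\partial\Sigma$. One of its three half-turns therefore acts without fixed points, and we take its axis as $\xi_0$. In both cases $\Sigma$ is of type $n$, and uniqueness follows from Proposition 5.2.

Statement (i) follows from Lemma 4.1 and Corollary 2.2. Statement (ii) is Lemma 5.1 with $\Sigma'=\Sigma$, together with Lemma 3.3 and the invariance of $\sigma_1\cdot\operatorname{length}$ under conformal maps that are homotheties on the boundary.

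For (iii), let $2\leq m<n$. Let $Y$ be the $m$-admissible map of height $T(M_{m-1})$ which Proposition 4.4 constructs from $M_{n-1}$. By Lemmata 3.3 and 4.3,
$$2\mathscr H^2(M_{m-1})\leq4mE(Y)<2\mathscr H^2(M_{n-1}).$$
Finally, [4, Theorem 1.1] provides for all large $n$ an embedded, $\mathbb A_n$-invariant free boundary minimal surface with connected boundary and genus $n-1$. These surfaces converge as varifolds to the equatorial disc with multiplicity three. By uniqueness they are congruent to $M_{n-1}$, so the areas converge to $3\pi$. □

## A. Touching surfaces

Let $\Sigma$ and $\Sigma'$ be connected, properly embedded free boundary minimal surfaces which are tangent at a point $p$. If $p$ is an interior point, we use Cartesian coordinates $(s_1,s_2,s_3)$ centred at $p$ in which the common tangent plane is $\{s_3=0\}$. If $p\in\partial B^3$, we first apply an inversion centred at $-p$, and require in addition that the ball become $\{s_2\geq0\}$. Near $p$ the surfaces are graphs of analytic functions $v$ and $v'$ of $(s_1,s_2)$.

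**Lemma A.1.** *Suppose that $\Sigma\neq\Sigma'$.*

(i) *At a point of tangency, the lowest-order Taylor term of $d:=v-v'$ is a nonzero harmonic polynomial of degree at least $2$. In the boundary case it is even in $s_2$.*

(ii) *Every neighbourhood in $\Sigma'$ of a point of $\Sigma\cap\Sigma'$ contains points on both sides of $\Sigma$.*

*Proof.* If $d$ vanished identically, the surfaces would coincide by analytic continuation. In our coordinates the ambient metric is conformally Euclidean, and $v,v'$ solve the same minimal surface equation. Hence $d$ solves a homogeneous linear elliptic equation whose principal part at the origin is the Laplacian. Its lowest-order term is therefore harmonic, and has degree at least $2$ by tangency. In the boundary case, orthogonality gives $\partial_2v=\partial_2v'=0$ on $\{s_2=0\}$, so this term is even in $s_2$. This proves (i).

A homogeneous harmonic polynomial of degree at least $2$ changes sign in every half-plane through the origin, which gives (ii) at points of tangency. At transverse interior points (ii) is clear. At a boundary point both tangent planes contain the radial direction, so if they differ, the boundary curves cross transversally. □

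## B. Surfaces with many symmetries

*Proof of Corollary 1.2.* Let $G$ and $G_0$ be as in Corollary 2.2, and set $n:=|G_0|$. From $4n\geq|G|>2g+4$ we get $n>g/2+1$. Hence $n\geq2$, and we may assume that $G_0=C_n$.

Formula (1) leaves only two possibilities: either $n=g+1$, or $n=g$ with $\gamma=1$ and $j=0$. In both cases $|G|>2n$, so $G/G_0\cong\mathbb Z_2^2$. The group $G$ normalises $C_n$ and thus preserves $\xi_0$, whose poles lie on different sides of $\Sigma$. Consequently $G$ contains a vertical reflection, say $R_0$, and a half-turn $J$ around a horizontal line. If $n=g+1$, then $\Sigma$ is of type $n$ and Proposition 5.2 applies.

It remains to exclude $\gamma=1$, $j=0$. The involutions induced by $J$ and $R_0$ on $D$ commute, so $J$ acts by $(W,y)\mapsto(\pm\overline W,-y)$. With the positive sign, $G$ would contain the reflection in the plane $\{y=0\}$. That reflection would fix the at least $2n\geq4$ zeros of $y$ on $\partial\Sigma$, whereas a nontrivial isometry of a circle has at most two fixed points. So the sign is negative.

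The fixed set of $R_0$ in $D$ is $\{\operatorname{Im}W=0\}$. It consists of one arc and some number $k$ of closed curves, and it divides $D$ into two mirror halves. Each half is connected and has $k+1$ boundary components. If $\gamma'$ denotes the genus of a half, then $1=\gamma=k+2\gamma'$, so $k$ is odd.

On the other hand, $W$ has exactly one zero, since $j=0$. By Lemma 2.3 it changes sign there along the fixed set, so this zero lies on the arc. Thus $W$ has a strict sign on each closed curve, and $J$ exchanges the positive curves with the negative ones. Hence $k$ is even, a contradiction. □
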